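\documentclass{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}

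\begin{document}
\title{Unitary companions of linear differential equations\\ with vanishing $p$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grothendieck's $p$-curvature conjecture predicts that a linear differential equation with a full basis of solutions modulo almost all primes has finite monodromy. In particular, all Galois conjugates of the monodromy should be unitary. We prove that, for every automorphism $\sigma$ of $\C$, the semisimplified monodromy of such an equation has a \emph{companion} whose $\sigma$-conjugate is unitary. This is a representation with the same Zariski closure, the same local monodromy and the same cohomology. Neither rigidity nor geometric origin is assumed, and the base may have any dimension.

It follows that the conjecture holds for every Fuchsian equation, whatever its singular points and accessory parameters, unless its exponent differences satisfy one of finitely many explicit linear relations. It also holds for every integral local system which is determined by the three invariants above. This contains the rigid case of Katz and the privileged case of Esnault and Groechenig.
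\end{abstract}

\section{Introduction}

Consider a linear differential equation
\begin{equation}\label{eq:deq}
Ly=y^{(n)}+c_{n-1}(x)y^{(n-1)}+\ldots+c_0(x)y=0,\qquad c_i\in\Qb(x),
\end{equation}
whose reduction modulo almost every prime has a full basis of rational solutions. Grothendieck conjectured that all solutions of \eqref{eq:deq} are then algebraic. The main known results are the following.
\begin{enumerate}[(i)]
\item The equation is Fuchsian, its local exponents are rational, and its local solutions contain no logarithms \cite{Kat70, Hon81}. F\"urnsinn and Hauser \cite{FH23} derive the last assertion from their version of Fuchs' theorem in positive characteristic.
\item The conjecture holds if the differential Galois group has solvable identity component \cite{CC85, Bos01, And04}.
\item It holds for Picard--Fuchs equations and for hypergeometric equations \cite{Kat72, BH89}. In the hypergeometric case the hypothesis amounts to an interlacing condition on all Galois conjugates of the local monodromy.
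\item It holds for rigid equations on $\PP^1$ \cite{Kat96} and, by recent work of Esnault and Groechenig \cite{EG26}, for privileged local systems in any dimension.
\item There are further results when the underlying curve is generic in moduli \cite{Sha18, PSW21}.
\end{enumerate}
A typical equation has accessory parameters, has a non-solvable group, and is not known to come from geometry. Of the above results only (i) applies to it, and (i) looks at each singular point separately.

The present paper draws a global conclusion from Grothendieck's hypothesis, valid for all equations. Let $M:\pi_1(X)\to\GL_n(\C)$ be the semisimplified monodromy of a connection on a smooth variety $X$ which satisfies the hypothesis, and let $G$ be the Zariski closure of its image. Our main result, Theorem~\ref{thm:comp}, says:

\begin{quote}
\emph{For every $\sigma\in\mathrm{Aut}(\C)$ there is a representation $M':\pi_1(X)\to G$ with Zariski dense image, with the same local monodromy classes in $G$ and the same cohomology as $M$, such that $\sigma\circ M'$ is unitary.}
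\end{quote}

\noindent This has the following consequences.
\begin{enumerate}[(a)]
\item The interlacing condition of (iii) extends to all Fuchsian equations. Every Galois conjugate of the tuple of local monodromy classes must be realized by unitary matrices with product $1$ (Theorem~\ref{thm:horn}).
\item The conjecture holds for every Fuchsian equation whose $d$ exponent differences $\delta_1,\ldots,\delta_d$ satisfy no relation
\[
c_1\delta_1+\ldots+c_d\delta_d\in\Z,\qquad c_i\in\Z,\quad 0<\max|c_i|\leq(4d)^{4d+5}
\]
(Theorem~\ref{thm:generic}). Among the differences with denominator $N$, this leaves out a proportion $O_d(1/N)$. Nothing is assumed about the singular points, the apparent singularities or the accessory parameters.
\item The conjecture holds for every integral local system which is determined by its group, its local monodromy and its cohomology (Theorem~\ref{thm:isolated}). This covers both results in (iv), as well as rigid tuples in other reductive groups.
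\item The conjecture holds on every variety whose fundamental group has only virtually abelian unitary representations (Theorem~\ref{thm:group}).
\end{enumerate}
In (b), apart from the trivial case $d=0$, the conjecture is verified by exhibiting a residue class of primes modulo which there is no full basis of solutions.

\begin{ex}\label{ex:intro}
Consider the Heun operators
\[
L=\partial^2+\left(\frac{2/3}{x}+\frac{4/5}{x-1}+\frac{6/7}{x-t}\right)\partial+\frac{\alpha\beta x-q}{x(x-1)(x-t)},\qquad \alpha=\frac{817}{1155},\quad\beta=\frac{712}{1155},
\]
with $t,q\in\Qb$ and $t\neq0,1$. The exponent differences are $\frac13,\frac15,\frac17,\frac1{11}$, so the conditions in (i) are satisfied. We will see that, for every choice of $t$ and $q$, the $p$-curvature is non-zero for all large primes $p\equiv1051\bmod1155$.
\end{ex}

We do not prove the conjecture in general, nor its equivalence with B\'ezivin's conjecture, which is asked for in \cite{FH23}.

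The proof runs as follows. After passing to a finite cover, the equation becomes a connection without singularities on a projective variety. Its solutions modulo $p$ form a vector bundle, whose numerical invariants are the $p$-th roots of those of the equation. These bundles are sums of stable ones, and they stay in one bounded family as $p$ varies. Their Zariski closure in this family has a point of characteristic zero, and the corresponding complex bundle is unitary and flat. Extracting $p$-th roots becomes Galois conjugation in the limit.

The closest earlier work is that of Esnault and Groechenig \cite{EG20, EG26}. They also pass from vanishing $p$-curvature through stable bundles to unitarity, and they compare Frobenius with Galois conjugation of the coefficients. They do so for rigid or privileged connections, which are singled out in their moduli space. Our contribution is to dispense with any such assumption, to keep track of the monodromy group, and to derive (a)--(d). Semistability and boundedness of Frobenius descents were used by Esnault and Kisin \cite{EK18} under a hypothesis of B\'ezivin's kind, and Arapura \cite{Ara19} transports Frobenius to characteristic zero by means of ultraproducts. For a fixed prime, equations with prescribed exponents and a full basis of solutions were studied in \cite{Moc99, Oss06, Wak22}.

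\medskip
{\bf Structure of the paper.} Section~\ref{sec:zero} removes the singularities and lists the invariants to be preserved. In Section~\ref{sec:p} we compute these invariants for the bundle of solutions modulo $p$, return to characteristic zero, and prove the companion theorem. Section~\ref{sec:app} contains the applications (a)--(d) and ends with what remains open.

\section{Differential equations in characteristic zero}\label{sec:zero}

\subsection{Connections with finite local monodromy}\label{subsec:cover}

{\bf The setting.} We fix $\Qb\subseteq\C$ and write $\e(t)=\exp(2\pi it)$. Let $X$ be a smooth connected quasi-projective variety over $\Qb$. Let $\overline X$ be a smooth projective compactification whose boundary $D_1\cup\ldots\cup D_m$ has strict normal crossings, and let $\ell_j\in\pi_1(X)=\pi_1(X(\C),x_0)$ be a loop around $D_j$.

Let $E$ be a vector bundle of rank $n$ on $X$ with an integrable connection. A basis of the fiber at $x_0\in X(\Qb)$ gives the monodromy representation $M:\pi_1(X)\to\GL_n(\C)$. We denote by $G$ the Zariski closure of its image. We say that $E$ \emph{satisfies Grothendieck's hypothesis} if its $p$-curvature vanishes modulo almost all primes of a number field of definition. The conjecture asserts that $G$ is then finite. We use two known results.

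\begin{thm}[Katz, \cite{Kat70}]\label{thm:katz}
If $E$ satisfies Grothendieck's hypothesis, then $E$ has regular singularities and all $M(\ell_j)$ have finite order.
\end{thm}

\begin{thm}[Chudnovsky--Chudnovsky, Bost, Andr\'e, \cite{CC85, Bos01, And04}]\label{thm:solv}
If $E$ satisfies Grothendieck's hypothesis and the identity component of $G$ is solvable, then $G$ is finite.
\end{thm}

We call $E$ \emph{admissible} if it has regular singularities, all $M(\ell_j)$ have finite order, and $M$ is semisimple. Vanishing of the $p$-curvature passes to subquotients. So if $E$ satisfies Grothendieck's hypothesis, then its semisimplification does too, is admissible, and has the same local monodromy classes in $\GL_n$. Until the end of Section~\ref{sec:p}, $E$ is admissible. In particular, $G$ is reductive, though possibly disconnected.

\medskip
{\bf Removing the singularities.} By Kawamata's covering lemma \cite[Thm.~1-1-1]{KMM87} there are a smooth projective variety $Y$ and a finite Galois cover $f:Y\to\overline X$, with group $\Gamma$, whose ramification index along $D_j$ is divisible by the order of $M(\ell_j)$. Put $Y^\circ=f^{-1}(X)$ and $r=\dim Y$. The pull-back of $E$ to $Y^\circ$ has regular singularities and trivial local monodromy. By \cite{Del70} it extends uniquely to a connection $\EE$ on $Y$ without singularities. By uniqueness, $\EE$ is defined over $\Qb$ and $\Gamma$-equivariant. Semisimplicity is preserved by restriction to subgroups of finite index, so
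\[
\EE=\EE_1\oplus\ldots\oplus\EE_s
\]
with irreducible connections $\EE_\nu$. The summands need not be equivariant.

Fix $y_0\in Y(\Qb)$ above $x_0$ and a general point $y_j\in Y(\Qb)$ above $D_j$. The stabilizer of $y_j$ is cyclic. For a suitable generator $\gamma_j$ of it, parallel transport along a suitable path from $y_0$ to $y_j$ identifies $M(\ell_j)$ with the action of $\gamma_j$ on the fiber $\EE_{y_j}$. The generator and the path depend only on $f$, not on $E$.

Choose a finite set $\Sigma$ of pairs $(\gamma,y)\in\Gamma\times Y(\Qb)$ with $\gamma y=y$. We require that it contains all $(\gamma_j,y_j)$ and, for each $\gamma$, a pair $(\gamma,y)$ with $y$ in each connected component of the fixed locus of $\gamma$ in $Y^\circ$.

\begin{lem}\label{lem:descent}
Let $\V$ be a $\Gamma$-equivariant complex local system of rank $n$ on $Y$. If $\tr(\gamma\mid\V_y)=n$ for all $(\gamma,y)\in\Sigma$ with $y\in Y^\circ$, then $\V|_{Y^\circ}$ is the pull-back of a local system on $X$.
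\end{lem}

\begin{proof}
A matrix of finite order with trace $n$ is the identity, and the trace of $\gamma$ is locally constant on its fixed locus. So the stabilizer of every point of $Y^\circ$ acts trivially on the stalk. Hence $(f_*\V)^\Gamma$ is a local system on $X$, and it pulls back to $\V|_{Y^\circ}$.
\end{proof}

\subsection{The invariants of a connection}

Fix an ample divisor $H$ on $Y$. Let $K\subseteq\Qb$ be a number field, Galois over $\Q$, over which $H$ and all data of Section~\ref{subsec:cover} are defined.

A \emph{tensor construction} $T$ is a composition of direct sums, tensor products, duals and exterior powers. It commutes with arbitrary pull-backs of vector bundles. We attach three kinds of invariants to $T$.
\begin{enumerate}[(1)]
\item The space $I_T\subseteq T(K^n)$ consists of the values at $y_0$ of the $\Gamma$-invariant horizontal sections of $T(\EE)$. Thus $I_T\otimes_K\C$ is the space of $G$-invariants in $T(\C^n)$.
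\item For $u\in I_{\End T}$, where $\End T=T\otimes T^\vee$, let $\widetilde u$ be the invariant horizontal endomorphism of $T(\EE)$ with value $u$ at $y_0$. For $(\gamma,y)\in\Sigma$ put
\[
t(u,\gamma,y)=\tr\big(\widetilde u\circ\gamma\mid T(\EE)_y\big)\in K.
\]
In particular, $t(u,\gamma_j,y_j)=\tr\big(u\circ T(M(\ell_j))\big)$.
\item For $\gamma\in\Gamma$ and $i\geq0$ put
\[
h(T,i,\gamma)=\tr\big(\gamma\mid H^i_\dR(Y,T(\EE))\big)\in K.
\]
This is the character of the $\Gamma$-module $H^i(Y,T(M))$, the cohomology of the equivariant local system on $Y(\C)$ defined by $T\circ M$.
\end{enumerate}

\begin{lem}\label{lem:recognize}
(a) A reductive subgroup of $\GL_n(\C)$ whose invariants in $T(\C^n)$ are $I_T\otimes\C$ for all $T$ equals $G$.

(b) Let $g,g'\in G$ have finite order. If $\tr(u\circ T(g))=\tr(u\circ T(g'))$ for all $T$ and all $u\in I_{\End T}$, then $g$ and $g'$ are conjugate in $G$.
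\end{lem}

\begin{proof}
A reductive subgroup of $\GL_n(\C)$ is the subgroup fixing all its invariant tensors, and each of its irreducible representations is a summand of some $T(\C^n)$ \cite[Prop.~3.1]{Del82}. This gives (a).

The equality in (b) extends linearly to $I_{\End T}\otimes\C$, which contains a projector onto each summand. So all irreducible characters of $G$ agree on $g$ and $g'$. Conjugate both elements into one maximal compact subgroup. Its irreducible characters are the restrictions of those of $G$, and they separate its conjugacy classes.
\end{proof}

\subsection{Unitary bundles}

Slopes and stability always refer to $H$.

\begin{thm}[Narasimhan--Seshadri, Donaldson, Uhlenbeck--Yau, \cite{NS65, Don87, UY86}]\label{thm:duy}
Let $\BB$ be a slope-stable vector bundle on $Y_\C$ with $\ch_1(\BB)\cdot H^{r-1}=0$ and, if $r\geq2$, with $\ch_2(\BB)\cdot H^{r-2}=0$. Then $\BB\cong\V\otimes\OO_Y$ for a unitary local system $\V$.
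\end{thm}

For unitary $\V$, Hodge theory gives a functorial decomposition
\begin{equation}\label{eq:hodge}
H^i(Y,\V)=\bigoplus_{a+b=i}H^a(Y,\V\otimes\Omega_Y^b).
\end{equation}
For $i=0$ it says that holomorphic sections are flat. In particular, holomorphic maps between unitary flat bundles are flat.

\section{Differential equations in positive characteristic}\label{sec:p}

\subsection{The bundle of solutions}

We spread out all data over a ring $R=\OO_K[1/N_0]$, so that $Y$ is smooth and projective over $R$ with geometrically connected fibers. For a maximal ideal $\p$ of $R$ above $p$, let $\Bbbk$ be an algebraic closure of $R/\p$. A subscript $\p$ denotes base change to $\Bbbk$, and $F$ denotes the absolute Frobenius of $Y_\p$.

\begin{lem}\label{lem:irreducible}
For almost all $\p$, the connection $\EE_{\nu,\p}$ leaves invariant no saturated subsheaf $\mathcal S$ with $0<\mathrm{rk}\,\mathcal S<\mathrm{rk}\,\EE_\nu$ and slope $\geq0$.
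\end{lem}

\begin{proof}
The quotients $\EE_{\nu,\p}/\mathcal S$ are torsion free and their slopes are bounded above. By Grothendieck's lemma \cite[Lemme~2.5]{Gro61} they have only finitely many Hilbert polynomials. So they are points of a Quot scheme of finite type over $R$. Invariance of $\mathcal S$ is the vanishing of an $\OO$-linear map $\mathcal S\to(\EE_\nu/\mathcal S)\otimes\Omega^1$, which defines a closed subscheme. If this subscheme had points above infinitely many $\p$, it would have a $\Qb$-point. This contradicts the irreducibility of $\EE_\nu$.
\end{proof}

{\bf Cartier descent.} Fix $\sigma\in\mathrm{Aut}(\C)$. It restricts to an automorphism of $K$. We say that $\p$ has \emph{class $\sigma$} if
\begin{equation}\label{eq:class}
\sigma(a)^p\equiv a\bmod\p\qquad\text{for all }a\in\OO_K.
\end{equation}
By Chebotarev's theorem, infinitely many primes have class $\sigma$. Let $P$ be the set of primes of class $\sigma$ at which the $p$-curvature of $E$ vanishes.

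After discarding finitely many primes, the $p$-curvature of $\EE_\p$ vanishes for $\p\in P$, since it is $\OO$-linear and vanishes on a dense open set. By Cartier's theorem \cite[Thm.~5.1]{Kat70}, the horizontal sections of $\EE_\p$ form a vector bundle $\BB_\p$, on which a function acts through its $p$-th power, and
\[
F^*\BB_\p\cong\EE_\p,
\]
where $F^*\BB_\p$ carries its canonical connection. We call $\BB_\p$ the \emph{bundle of solutions}. It is $\Gamma$-equivariant and splits as $\bigoplus_\nu\BB_{\nu,\p}$ with $F^*\BB_{\nu,\p}\cong\EE_{\nu,\p}$.

At a point $y\in Y(\Bbbk)$, the map $b\mapsto F^*b$ is a Frobenius-semilinear bijection from the fiber of $\BB_\p$ to that of $\EE_\p$. We use it at $y_0$ to give $\BB_\p$ a basis there. In corresponding bases, the coordinates of vectors and the matrices of endomorphisms for $\BB_\p$ are the $p$-th roots of those for $\EE_\p$.

\medskip
{\bf Four properties.} Let $\BB=\bigoplus_\nu\BB_\nu$ be an equivariant bundle on a geometric fiber of $Y/R$, with a basis at $y_0$. We consider the following properties. In positive characteristic, their right hand sides are to be reduced modulo $\p$.
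\begin{enumerate}[({B}1)]
\item Each $\BB_\nu$ is slope-stable, and $\ch_i(\BB_\nu)\cdot H^{r-i}=0$ for $1\leq i\leq r$.
\item The values at $y_0$ of the invariant sections of $T(\BB)$ form the span of $\sigma(I_T)$.
\item There is an invariant endomorphism $v$ of $T(\BB)$ with value $\sigma(u)$ at $y_0$ such that $\tr(v\circ\gamma\mid T(\BB)_y)=\sigma(t(u,\gamma,y))$ for all $(\gamma,y)\in\Sigma$.
\item For all $i$ and $\gamma$, the trace of $\gamma$ on $\bigoplus_{a+b=i}H^a(Y,T(\BB)\otimes\Omega^b)$ is $\sigma(h(T,i,\gamma))$.
\end{enumerate}

\begin{prop}\label{prop:modp}
Fix $T$ and $u\in I_{\End T}$. For almost all $\p\in P$, the bundle $\BB_\p$ satisfies (B1)--(B4), and $\BB_{\nu,\p}$ has the Hilbert polynomial of the trivial bundle of the same rank.
\end{prop}

\begin{proof}
(B1) The flat bundle $\EE_\nu$ has trivial rational Chern classes. So for $i\geq1$ all intersection numbers of $\ch_i(\EE_\nu)$ with $H$ and the Chern classes of $Y$ vanish, and this persists modulo $\p$. Since $\ch_i(F^*\BB_{\nu,\p})=p^i\ch_i(\BB_{\nu,\p})$, the same numbers vanish for $\BB_{\nu,\p}$. The Riemann--Roch theorem gives the Hilbert polynomial.

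Suppose that $\BB_{\nu,\p}$ has a saturated subsheaf of intermediate rank and slope $\geq0$. As $F$ is flat, its pull-back is a saturated subsheaf of $\EE_{\nu,\p}$. It has slope $\geq0$ and is invariant under the connection. Lemma~\ref{lem:irreducible} excludes this for almost all $\p$.

(B2) The invariant horizontal sections of $T(\EE)$ form the kernel of a linear map between finitely generated $R$-modules of global sections. Their formation therefore commutes with reduction modulo almost all $\p$. The map $b\mapsto F^*b$ is a bijection from the invariant sections of $T(\BB_\p)$ to the invariant horizontal sections of $T(\EE_\p)$, and it raises the coordinates at $y_0$ to the $p$-th power. So the values in question are the $p$-th roots of the vectors in the reduction of $I_T$. By \eqref{eq:class} they form the reduction of $\sigma(I_T)$.

(B3) Let $v$ be the endomorphism with $F^*v=\widetilde u_\p$. Its value at $y_0$ and the traces of $v\circ\gamma$ are the $p$-th roots of those for $\widetilde u_\p$. Apply \eqref{eq:class} again.

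(B4) By the projection formula, $F_*$ of the de Rham complex of $T(\EE_\p)$ is $T(\BB_\p)\otimes F_*\Omega^\bullet$. The Cartier isomorphism thus gives a $\Gamma$-equivariant spectral sequence
\[
E_2^{a,b}=H^a(Y_\p,T(\BB_\p)\otimes\Omega^b)\ \Longrightarrow\ H^{a+b}_\dR(Y_\p,T(\EE_\p)).
\]
It is $\Bbbk$-linear if $\Bbbk$ acts on the abutment through $p$-th powers. If $\p$ is unramified and $p>r$, then $Y_\p$ lifts to $W_2(\Bbbk)$, and $F_*\Omega^\bullet\cong\bigoplus_b\Omega^b[-b]$ in the derived category of $\OO$-modules by Deligne and Illusie \cite{DI87}. So the spectral sequence degenerates, and the trace in (B4) is the $p$-th root of the trace of $\gamma$ on $H^i_\dR(Y_\p,T(\EE_\p))$. For almost all $\p$ the latter is the reduction of $h(T,i,\gamma)$. Now use \eqref{eq:class}.
\end{proof}

\subsection{The return to characteristic zero}

There is no reason for the bundles $\BB_\p$ to be reductions of one bundle over a number field. We replace such a bundle by a generic point.

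\begin{lem}\label{lem:genericpoint}
Let $Q$ be a scheme of finite type over $R$. For each $\p$ in an infinite set, let $q_\p\in Q$ be a point above $\p$. Then $Q$ has an integral closed subscheme $Z$, with function field of characteristic zero, such that every non-empty open subset of $Z$ contains $q_\p$ for infinitely many $\p$.
\end{lem}

\begin{proof}
Let $Z$ be minimal among the closed subsets containing infinitely many $q_\p$. Its proper closed subsets contain only finitely many of them. Hence $Z$ is irreducible and its non-empty open subsets have the stated property. As $Z$ lies in no closed fiber, its generic point has characteristic zero.
\end{proof}

\begin{prop}\label{prop:lift}
If $P$ is infinite, there is an equivariant bundle $\BB=\bigoplus_\nu\BB_\nu$ on $Y_\C$, with a basis at $y_0$, which satisfies (B1)--(B4) for all $T$ and $u$.
\end{prop}

\begin{proof}
By Langer's theorem \cite{Lan04a, Lan04b}, the slope-semistable torsion-free sheaves with a given Hilbert polynomial on the geometric fibers of $Y/R$ form a bounded family. For curves this is classical. Hence, by Proposition~\ref{prop:modp}, for each $\nu$ almost all $\BB_{\nu,\p}$ occur in one family of vector bundles over an $R$-scheme of finite type. Over the product of these schemes, the choices of a $\Gamma$-linearization of the direct sum and of a basis at $y_0$ are parametrized by a scheme $Q$ of finite type. The $\BB_\p$ define points $q_\p\in Q$.

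Take $Z$ as in Lemma~\ref{lem:genericpoint}, and embed its function field into $\C$ over $K$. The generic point of $Z$ then defines a bundle $\BB$ on $Y_\C$. Note that $Z$ does not depend on $T$ or $u$. We claim that a property which fails for $\BB$ fails on a non-empty open subset of $Z$. Since this subset contains infinitely many $q_\p$, that would contradict Proposition~\ref{prop:modp}.

For (B1), the intersection numbers are constant on $Z$. A destabilizing subsheaf of $\BB_\nu$ spreads out over a scheme of finite type dominating $Z$, whose image contains a non-empty open set. So $\BB$ satisfies (B1). By Theorem~\ref{thm:duy} and \eqref{eq:hodge}, a section of $T(\BB)$ is then determined by its value at $y_0$.

Now fix $T$ and $u$. Shrink $Z$ until the relative cohomology sheaves of $T(\BB)\otimes\Omega^b$ and of $\End T(\BB)$ are free and commute with base change. Shrink it further until the invariant sections form subbundles commuting with base change, which evaluation at $y_0$ embeds as subbundles. Then (B2) is an equality of two subbundles, and (B4) is an equality of regular functions. If one of them fails at the generic point, it fails on a non-empty open set. So (B2) and (B4) hold for all tensor constructions. By (B2) for $\End T$, there is over $Z$ a unique invariant endomorphism $v$ with value $\sigma(u)$. So (B3) is an equality of regular functions as well, and it holds for the same reason.
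\end{proof}

\subsection{The companion theorem}

A representation is called \emph{unitary} if it preserves a positive definite Hermitian form.

\begin{thm}[Unitary companions]\label{thm:comp}
Let $E$ be an admissible connection on $X$ with monodromy $M$, and let $G$ be the Zariski closure of its image. Let $\sigma\in\mathrm{Aut}(\C)$, and assume that the $p$-curvature of $E$ vanishes at infinitely many primes of class $\sigma$. Then there is a representation $M':\pi_1(X)\to G$ with the following properties.
\begin{enumerate}[(i)]
\item The representation $\sigma\circ M'$ is unitary.
\item The image of $M'$ is Zariski dense in $G$.
\item For every $j$, the elements $M'(\ell_j)$ and $M(\ell_j)$ are conjugate in $G$.
\item For every $T$ and $i$, the $\Gamma$-modules $H^i(Y,T(M'))$ and $H^i(Y,T(M))$ are isomorphic.
\end{enumerate}
In particular, if $E$ is semisimple and satisfies Grothendieck's hypothesis, such an $M'$ exists for every $\sigma$.
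\end{thm}

\begin{proof}
Take $\BB$ from Proposition~\ref{prop:lift}. By (B1) and Theorem~\ref{thm:duy}, $\BB=\V\otimes\OO_Y$ with $\V$ unitary. The $\Gamma$-linearization of $\BB$ is flat by \eqref{eq:hodge}. So $\V$ is equivariant, and after averaging its flat metric is $\Gamma$-invariant.

Apply (B3) with $T$ the identity construction and $u=1$. For $(\gamma,y)\in\Sigma$ with $y\in Y^\circ$ we have $t(1,\gamma,y)=n$, because $\EE|_{Y^\circ}$ is a pull-back from $X$. Hence $\tr(\gamma\mid\V_y)=n$. By Lemma~\ref{lem:descent}, $\V$ comes from a unitary representation $U:\pi_1(X)\to\GL_n(\C)$, which we write in the given basis at $y_0$. Put $M'=\sigma^{-1}\circ U$. Then (i) holds.

Sections of $T(\BB)$ are flat, so by (B2) the invariants of $U$ in $T(\C^n)$ are spanned by $\sigma(I_T)$. Hence those of $M'$ are $I_T\otimes\C$. As $U$ is semisimple, so is $M'$, and the Zariski closure of its image is reductive. Lemma~\ref{lem:recognize}(a) gives (ii).

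The element $U(\ell_j)$ is identified with the action of $\gamma_j$ on $\V_{y_j}$, so it has finite order. Since the endomorphism $v$ in (B3) is flat,
\[
\tr\big(\sigma(u)\circ T(U(\ell_j))\big)=\sigma\big(t(u,\gamma_j,y_j)\big)=\sigma\big(\tr(u\circ T(M(\ell_j)))\big).
\]
Applying $\sigma^{-1}$ and Lemma~\ref{lem:recognize}(b) gives (iii).

Finally, by \eqref{eq:hodge} and (B4), the character of $\Gamma$ on $H^i(Y,T(U))$ is $\sigma(h(T,i,\cdot))$. Cohomology of local systems commutes with automorphisms of the coefficient field. So the character of $H^i(Y,T(M'))$ is $h(T,i,\cdot)$, which proves (iv).

The last assertion follows from Theorem~\ref{thm:katz} and Chebotarev's theorem.
\end{proof}

\section{Examples and applications}\label{sec:app}

\subsection{The local exponents of Fuchsian equations}

We return to equation \eqref{eq:deq}. By Cartier's theorem, its reduction has a full basis of rational solutions if and only if its $p$-curvature vanishes.

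\begin{thm}[Unitary condition on the exponents]\label{thm:horn}
Let $L$ be a Fuchsian operator of order $n$ with singular points $a_1,\ldots,a_m\in\PP^1(\Qb)$. Assume that its local solutions contain no logarithms and that its exponents $\rho_{j,1},\ldots,\rho_{j,n}$ at $a_j$ are rational, with common denominator $N$. Let $k$ be prime to $N$, and suppose that the $p$-curvature of $L$ vanishes at infinitely many primes $\p$ with $kp\equiv1\bmod N$. Then there are unitary matrices $U_1,\ldots,U_m$ with
\[
U_1\cdots U_m=1,\qquad U_j\ \text{having eigenvalues}\ \e(k\rho_{j,1}),\ldots,\e(k\rho_{j,n}).
\]
If $L$ is irreducible, the $U_j$ can be chosen to generate an irreducible group.
\end{thm}

\begin{proof}
Let $E$ be the semisimplification of the connection defined by $L$, and choose $K$ to contain $\e(1/N)$. Infinitely many of the given primes have the same class $\sigma$, and $\sigma(\e(1/N))=\e(k/N)$ by \eqref{eq:class}. Choose the loops so that $\ell_1\cdots\ell_m=1$. Take $M'$ from Theorem~\ref{thm:comp} and put $U_j=\sigma(M'(\ell_j))$, written in an orthonormal basis.
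\end{proof}

\begin{rem}
The existence of such matrices is equivalent to a finite system of linear inequalities in the fractional parts of the $k\rho_{j,i}$, described by quantum Schubert calculus \cite{AW98, Bel01}. For irreducible hypergeometric equations it is the interlacing condition of \cite{BH89}.
\end{rem}

{\bf Example~\ref{ex:intro} (cont.)} Here $N=1155$, and $k=211$ is inverse to $1051$. The matrices $U_1,U_2,U_3$ would have eigenvalues $1$ and $\e(\theta_j)$, with $\theta_j=\frac13,\frac15,\frac17$. The matrix $\e(-\theta_j/2)U_j$ lies on the unit sphere $\mathrm{SU}(2)$, at distance $\pi\theta_j$ from $1$. By the triangle inequality, the eigenvalues of $U_1U_2U_3$ are of the form $\e(\theta)$ with $0\leq\theta\leq\theta_1+\theta_2+\theta_3=\frac{781}{1155}$. But those of $U_4^{-1}$ are $\e(-k\alpha)=\e(\frac{863}{1155})$ and $\e(-k\beta)=\e(\frac{1073}{1155})$. So the matrices do not exist.

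\medskip
{\bf Exponent differences.} Let $L$ be any Fuchsian operator. Call a singular point \emph{essential} if its exponents are not all congruent modulo $\Z$. At each essential point choose representatives $\rho_0,\ldots,\rho_l$ of the distinct classes of exponents modulo $\Z$, and form $\rho_1-\rho_0,\ldots,\rho_l-\rho_0$. The list $\delta=(\delta_1,\ldots,\delta_d)$ of all these numbers is the vector of \emph{exponent differences} of $L$. A \emph{small relation} is a vector $c\in\Z^d$ with
\[
c\cdot\delta\in\Z\qquad\text{and}\qquad0<\max_i|c_i|\leq B:=(4d)^{4d+5}.
\]
We write $\|t\|$ for the distance from $t\in\R$ to the nearest integer.

\begin{lem}\label{lem:dense}
Let $d\geq1$, and let $\delta\in(\frac1N\Z)^d$ have no small relation. For every $w\in\R^d$ there is a $k$ prime to $N$ with $\|k\delta_i-w_i\|\leq\frac1{8d}$ for all $i$.
\end{lem}

\begin{proof}
Put $A=64d^4$ and
\[
g(t)=\prod_{i=1}^d\cos^{2A}\big(\pi(t_i-w_i)\big)=\sum_{\max|c_i|\leq A}g_c\,\e(c\cdot t).
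\]
Then $\sum_c|g_c|=1$, and $g_0=\big(4^{-A}\binom{2A}{A}\big)^d\geq(2\sqrt A)^{-d}=(4d)^{-2d}$.

For $c\neq0$ in this sum, let $q$ be the denominator of $c\cdot\delta$. Since $qc$ is not a small relation, $q>B/A\geq16(4d)^{4d}$. The mean of $\e(kc\cdot\delta)$ over $k\in(\Z/N\Z)^\times$ is $\mu(q)/\varphi(q)$, where $\mu$ and $\varphi$ are the functions of M\"obius and Euler. Moreover, $\varphi(q)\geq\sqrt{q/2}>2(4d)^{2d}$. Hence the mean of $g(k\delta)$ exceeds $\frac12(4d)^{-2d}$.

On the other hand, if $\|t_i-w_i\|>\frac1{8d}$ for some $i$, then
\[
g(t)\leq\cos^{2A}\Big(\frac\pi{8d}\Big)\leq\exp(-\pi^2d^2)<\tfrac12(4d)^{-2d}.
\]
So this cannot be the case for all $t=k\delta$.
\end{proof}

\begin{thm}[The conjecture for general exponents]\label{thm:generic}
Let $L\in\Qb(x)[\partial]$ be a Fuchsian operator whose exponent differences have no small relation. Then Grothendieck's conjecture holds for $L$. More precisely, if $d\geq1$ then $L$ does not satisfy Grothendieck's hypothesis. If in addition the exponents are rational and there are no logarithms, the $p$-curvature is non-zero for almost all primes $p$ in some invertible residue class.
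\end{thm}

\begin{proof}
By Theorem~\ref{thm:katz} we may assume that the exponents are rational, with common denominator $N$, and that there are no logarithms. If $d=0$, the monodromy group is generated by scalars of finite order and is finite.

Let $d\geq1$. Let $a_1,\ldots,a_l$ be the essential points, so that $l\leq d$, and let $\delta_1$ belong to $a_1$. By Lemma~\ref{lem:dense} there is a $k$ prime to $N$ with
\[
\|k\delta_1-\tfrac12\|\leq\tfrac1{8d},\qquad\|k\delta_i\|\leq\tfrac1{8d}\quad\text{for }i\geq2.
\]
We show that the matrices of Theorem~\ref{thm:horn} do not exist for this $k$. For a unitary matrix $U$, let $\lambda(U)$ be its distance, in the operator norm, from the unitary scalars. Then $\lambda(U^{-1})=\lambda(U)$ and $\lambda(UV)\leq\lambda(U)+\lambda(V)$. At the inessential points $U_j$ is scalar, so
\[
\lambda(U_1)\leq\lambda(U_2)+\ldots+\lambda(U_l)\leq(l-1)\frac{2\pi}{8d}<\frac\pi4.
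\]
But $U_1$ has two eigenvalues with quotient $\e(k\delta_1)$. Hence
\[
\lambda(U_1)\geq\tfrac12\,|1-\e(k\delta_1)|\geq\cos\frac\pi8>\frac\pi4,
\]
a contradiction. So the $p$-curvature vanishes at only finitely many $\p$ with $kp\equiv1\bmod N$.
\end{proof}

\begin{rem}
A given small relation holds for at most $BN^{d-1}$ of the $N^d$ vectors in $(\frac1N\Z/\Z)^d$. So the theorem applies to all but a proportion $B(2B+1)^d/N$ of them.
\end{rem}

\subsection{Equations of order two}

For small denominators it is better to apply Theorem~\ref{thm:horn} directly.

\begin{cor}\label{cor:two}
Let $L$ be Fuchsian of order two. Assume that the exponent differences at its $l\geq1$ essential points are rational, with pairwise coprime denominators $N_1,\ldots,N_l$. Put $\epsilon=0$ if some $N_j$ is even, and $\epsilon=1/\max_jN_j$ otherwise. If
\[
\frac1{N_1}+\ldots+\frac1{N_l}+\epsilon<1,
\]
then $L$ does not satisfy Grothendieck's hypothesis. In particular, the conjecture holds for $L$.
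\end{cor}

\begin{proof}
Assume that the hypothesis holds, and write $\delta_j=b_j/N_j$. Let $k$ be odd and prime to all $N_j$. After changing $k$ modulo $2N_1\cdots N_l$ it is prime to $N$, and Theorem~\ref{thm:horn} applies. Multiply each $U_j$ by $\e(-k\tau_j)$, where $\tau_j$ is the mean of the two exponents at $a_j$. At the essential points we obtain $V_j\in\mathrm{SU}(2)$ with eigenvalues $\e(\pm k\delta_j/2)$, and at the others we obtain signs. The sum of all $2\tau_j$ is an integer and $k$ is odd. Therefore $V_1\cdots V_l=\pm1$, with a sign independent of $k$.

Choose $k$ with $kb_j\equiv1\bmod N_j$ for all $j$. Then $V_j=(-1)^{(kb_j-1)/N_j}W_j$, where $W_j$ has distance $\pi/N_j$ from $1$ on the unit sphere $\mathrm{SU}(2)$. We now choose a second value $k'$ which changes exactly one of these signs.

If some denominator is even, say $N_1$, take $k'=k+N_1\cdots N_l$. This changes the sign for $j=1$ only, and none of the distances.

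If all are odd, let $N_1$ be the largest. Take $k'$ odd with $k'b_1\equiv2\bmod N_1$ and $k'b_j\equiv1\bmod N_j$ for $j\geq2$. The signs and distances for $j\geq2$ are unchanged. For $j=1$ the sign changes from $(-1)^{b_1-1}$ to $(-1)^{b_1}$, and the distance becomes $2\pi/N_1$.

So for one of $k$ and $k'$ we have $W_1\cdots W_l=-1$, which has distance $\pi$ from $1$. The triangle inequality gives $1\leq\sum_j1/N_j+\epsilon$, a contradiction.
\end{proof}

\begin{ex}
Take four essential points with pairwise coprime denominators. The inequality fails only for $(2,3,5,N_4)$, for $(2,3,7,N_4)$ with $N_4\leq41$, and for $(2,3,11,13)$. In all other cases the conjecture holds for the whole family of Heun equations, also after adding apparent singularities.
\end{ex}

\subsection{The $p$-curvature conjecture in any dimension}

{\bf Isolated local systems.} Let $E$ be admissible. We call $M$ \emph{isolated} if, for some cover $Y$ as in Section~\ref{subsec:cover}, every representation $M':\pi_1(X)\to G$ with properties (ii)--(iv) of Theorem~\ref{thm:comp} is isomorphic to $M$. We call $M$ \emph{integral} if all its traces are algebraic integers. This holds, for instance, for subquotients of Gauss--Manin connections.

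\begin{thm}\label{thm:isolated}
Let $E$ be a semisimple connection which satisfies Grothendieck's hypothesis. If $M$ is isolated, then $\sigma\circ M$ is unitary for every $\sigma\in\mathrm{Aut}(\C)$. If $M$ is also integral, then $G$ is finite.
\end{thm}

\begin{proof}
The first assertion is Theorem~\ref{thm:comp} with $M'\cong M$. Now let $M$ be integral. Since $\pi_1(X)$ is finitely generated, the traces lie in a finitely generated field, and hence in a number field. They are algebraic integers whose conjugates all have absolute value at most $n$. So they form a finite set.

The algebra spanned by the image of $M$ is semisimple, so the form $\tr(ab)$ is non-degenerate on it. Choose a basis $g_1,\ldots,g_e$ of this algebra inside the image. An element $g$ of the image is determined by the numbers $\tr(gg_i)$. Thus the image is finite.
\end{proof}

\begin{ex}
(a) An irreducible local system is \emph{privileged} in the sense of \cite{EG26} if it is determined, among irreducible ones, by its local monodromy classes in $\GL_n$, by the dimension of the tangent space to its moduli space, and possibly by its determinant, which is then assumed to have finite order. For finite local monodromy this tangent space is $H^1(Y,\End M)^\Gamma$, or its trace-free part. Replacing $Y$ by an \'etale cover, we may assume that a determinant of finite order factors through $\Gamma$. It is then recorded by $H^0(Y,\Lambda^nM)$. So privileged systems with finite local monodromy are isolated. They are integral by \cite{EG26}. Hence Theorem~\ref{thm:isolated} recovers the main theorem of that paper, and with it Katz's theorem for rigid equations on $\PP^1$.

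(b) Let $X\subseteq\PP^1$, and let $G$ be connected and semisimple. Suppose that, up to conjugation, $(M(\ell_j))_j$ is the only tuple in its $G$-conjugacy classes which has product $1$ and generates a Zariski dense subgroup. Then $M$ is isolated, even if it deforms in $\GL_n$. If $M$ is also cohomologically rigid as a $G$-local system, it is integral by \cite{KP22}. So the conjecture holds for it.
\end{ex}

{\bf Varieties with few unitary representations.} The last application uses only property (ii).

\begin{thm}\label{thm:group}
Assume that every unitary representation of $\pi_1(X)$ of dimension $n$ has virtually abelian image. Then Grothendieck's conjecture holds for all connections of rank $n$ on $X$.
\end{thm}

\begin{proof}
Let $E$ satisfy the hypothesis. Apply Theorem~\ref{thm:comp} with $\sigma=\mathrm{id}$ to its semisimplification. The Zariski closure of the semisimplified monodromy contains a dense virtually abelian subgroup, so its identity component is abelian. The group $G$ of $E$ is an extension of this closure by a unipotent group. Now Theorem~\ref{thm:solv} applies.
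\end{proof}

By Margulis' superrigidity \cite{Mar91}, the assumption holds for all $n$ if $\pi_1(X)$ is an arithmetic subgroup of a $\Q$-simple group of real rank at least two without compact real factors. For the conjecture on locally symmetric varieties, compare Farb and Kisin \cite{FK09}.

\subsection{Outlook}

Theorem~\ref{thm:comp} constrains a connection only when unitary representations are scarce. On a projective curve of genus at least two they are plentiful, and this case contains the full difficulty of the conjecture. Lam\'e equations also escape Theorem~\ref{thm:generic}, since three of their exponent differences equal $\frac12$.

The main question left open is whether $M'$ can always be taken equal to $M$. By the proof of Theorem~\ref{thm:isolated}, a positive answer would give the conjecture for all integral local systems. This would include all subquotients of Gauss--Manin connections, a case recorded as open in \cite{EG26}.

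Finally, we have used only one Frobenius descent. Integrality of the solutions, as in B\'ezivin's conjecture, provides infinitely many. To compare the two conjectures, as proposed in \cite{FH23}, one would have to show that $\BB_\p$ descends again. Our method does not give this.

\end{document}
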